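# Optimal robust classifiers are smooth up to dimension seven

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a regularity theory for adversarial training of binary classifiers under Euclidean attacks. In dimension $d\le7$, for smooth positive densities and small budgets, every minimizer locally has a smooth decision boundary, however irregular the Bayes classifier is. This fails for every $d\ge8$, where the Simons cone is an optimal robust classifier for two centred Gaussians. In those dimensions we show that the singular set has codimension eight down to the scale of the budget. These results solve the Bernstein problem for the nonlocal Minkowski perimeter. Finally, in every dimension, if the Bayes boundary is nondegenerate and the budget is small, the minimizer is unique and depends smoothly on the budget.

## 1. Introduction

Let $d\ge2$, and let $\mu_i=\rho_i\,dx$, $i=0,1$, be the unnormalized distributions of two classes in $\mathbb R^d$. A classifier is a Borel set $A$, the set of points labelled 1. Write $A^\varepsilon=\{x:\operatorname{dist}(x,A)<\varepsilon\}$. Adversarial training with budget $\varepsilon>0$ minimizes $J(A)=J(A;\mathbb R^d)$, where
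$$J(A;D)=\mu_0(A^\varepsilon\cap D)+\mu_1((A^c)^\varepsilon\cap D).$$
The risk $J(A)$ is the standard risk plus $\varepsilon$ times the adversarial total variation of $1_A$, and minimizers exist [BGM]. Bungert and Schmitt [BS] recently characterized the subdifferential of this total variation by duality. Here we derive a pointwise optimality condition and use it to determine the geometry of minimizers.

### Previous results

* Bungert, García Trillos and Murray [BGM] proved, for arbitrary data, that *some* minimizer has a $C^{1,1/3}$ boundary.
* García Trillos and Murray [GM] showed that a sufficiently regular minimizer, with outer normal $\nu$ and principal curvatures $\kappa_j$ (positive for balls), satisfies
$$\rho_0(x+\varepsilon\nu)\prod_j(1+\varepsilon\kappa_j)=\rho_1(x-\varepsilon\nu)\prod_j(1-\varepsilon\kappa_j)\quad\text{on }\partial A.\tag{1}$$
Differentiating in $\varepsilon$, they obtained an evolution of mean curvature type. For $d\ge2$, their proof that it describes minimizers is conditional on the existence of a regular solution.
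* Bungert and Stinson [BSt] found the Γ-limit as $\varepsilon\to0$. For smooth nondegenerate data, Morris and Murray [MM] bounded the Hausdorff distance to the Bayes classifier by $O(\varepsilon^{1/(d+2)})$. Morris, Murray and Stinson [MMS] improved this to $O(\varepsilon)$, noting that the regularity of minimizers is not well understood.
* For $\rho_0=\rho_1=1$ we have $J(A;D)=|D|+2\varepsilon\operatorname{Per}_\varepsilon(A;D)$, where $\operatorname{Per}_\varepsilon(A;D)=|(\partial A)^\varepsilon\cap D|/(2\varepsilon)$ is the Minkowski perimeter. Cesaroni, Dipierro, Novaga and Valdinoci [CDNV] classified its entire minimizers in dimension one, and showed that a large volume term can produce arbitrarily irregular minimizers. They posed the regularity theory and the Bernstein problem as open problems.

### New results

Call $A$ a *minimizer in* an open set $\Omega$ if $J(A;D)\le J(A';D)$ whenever $D\Subset\Omega$ is open and $(A\triangle A')^\varepsilon\subset D$. A minimizer of $J$ is a minimizer in every $\Omega$.

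Call $p\in\partial A$ *regular* if, near $p$, the topological boundary $\partial A$ is a $C^{2,1/2}$ hypersurface with $A$ on exactly one side, $\varepsilon|\kappa_j|<1$, and (1) holds. The other boundary points form $\operatorname{Sing}A$. Equation (1) is elliptic, so the regular part is $C^\infty$ if the densities are positive and $C^\infty$. Throughout, $f_i=\log\rho_i$.

**Theorem 1 (Regularity).** *Let $A$ be a minimizer in $B_R$ with $0\in\partial A$, and let $f_0,f_1$ be $L$-Lipschitz in $B_R$. Put $\ell=\min\{R,\sqrt{\varepsilon/L}\}$, with $\ell=R$ if $L=0$.*

*(i) Let $d\le7$. There are $c,C>0$, depending only on $d$, such that if $\varepsilon\le c\ell$, then $\partial A\cap B_{c\ell}$ lies on a single graph, all its points are regular, and $|\kappa_j|\le C/\ell$ there.*

*(ii) Let $d\ge8$ and $\eta>0$. There are $c,C>0$, depending only on $d,\eta$, such that if $\varepsilon\le c\ell$, then $\operatorname{Sing}A\cap B_{c\ell}$ is covered by $C(\ell/\varepsilon)^{d-8+\eta}$ balls of radius $\varepsilon$.*

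**Corollary 2.** *Let $d\le7$, let $\rho_0,\rho_1$ be integrable and locally Lipschitz, and let $K\subset\{\rho_0+\rho_1>0\}$ be compact. For all small $\varepsilon$, every minimizer $A$ of $J$ is regular at every point of $\partial A\cap K$, with $|\kappa_j|\le C\varepsilon^{-1/2}$. If the densities are smooth, so is $\partial A$ near these points.*

Nothing is assumed about the set $\{\rho_0=\rho_1\}$. The restriction on the dimension is sharp. For $d\ge8$, write points as $(x,y,z)\in\mathbb R^4\times\mathbb R^4\times\mathbb R^{d-8}$, and let $\mathsf S=\{|x|>|y|\}$ be the Simons cone.

**Theorem 3 (Singular minimizers).** *Let $d\ge8$.*

*(i) For $\rho_0=\rho_1=1$ and every $\varepsilon>0$, the set $\mathsf S$ is a minimizer in $\mathbb R^d$.*

*(ii) Let $\rho_1=\gamma e^{-|x|^2-2|y|^2-|z|^2}$ and $\rho_0=\gamma e^{-2|x|^2-|y|^2-|z|^2}$, where $\gamma$ is a normalizing constant, and let $\varepsilon\le1/432$. Then $\mathsf S$ minimizes $J$. Every minimizer has the same boundary as $\mathsf S$ in $\{|x|+|y|>\sqrt2\varepsilon\}$, and thus has curvatures arbitrarily close to $1/\varepsilon$.*

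In particular, the exponent $d-8$ in Theorem 1 cannot be lowered.

**Corollary 4 (Bernstein problem).** *For $d\le7$, every entire ("Class A") minimizer of $\operatorname{Per}_\varepsilon$ is $\emptyset$, $\mathbb R^d$ or a half-space. For every $d\ge8$ this is false.*

For nondegenerate data there is no restriction on the dimension.

**Theorem 5 (Uniqueness and smooth evolution).** *Let $\rho_0,\rho_1$ be smooth, positive and integrable, and put $h=f_1-f_0$. Assume*
$$\liminf_{|x|\to\infty}|h|>0,\qquad|\nabla f_0|+|\nabla f_1|\le C(1+|h|),\qquad\nabla h\ne0\ \text{ on }\Sigma=\{h=0\}\ne\emptyset.$$
*Let $\nu_0$ be the outer normal of the Bayes classifier $\{h>0\}$. There are $\varepsilon_0>0$ and $w\in C^\infty(\Sigma\times[0,\varepsilon_0))$, with $w(\cdot,0)=0$, such that for $0<\varepsilon<\varepsilon_0$ the minimizer of $J$ is unique up to the labels of its boundary points. Its boundary is $\{x+w(x,\varepsilon)\nu_0(x):x\in\Sigma\}$ and satisfies (1). With $\rho=\rho_0+\rho_1$ and $H$ the sum of the principal curvatures of $\Sigma$,*
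$$\partial_\varepsilon w(\cdot,0)=-\frac{\rho H+\nabla\rho\cdot\nu_0}{|\nabla(\rho_1-\rho_0)|}.\tag{2}$$

This supplies the smooth evolution whose existence is assumed in [GM].

### Method and background

We show that every minimizer solves (1) in a viscosity sense, but only for test surfaces of curvature less than $1/\varepsilon$ that obey a nonlocal ball condition. From this we prove an improvement of flatness that is uniform at scales both above and below $\varepsilon$.

The quadratic iteration, the sliding paraboloids and the use of energy to exclude multiple sheets follow ideas of Savin [S1, S2]. We replace his Harnack inequality by a single measure estimate. The compactness step is a local version of the Γ-convergence in [CLL, BSt]. Theorem 3 is proved by a dual certificate, in the spirit of [BCM, PJ, BS], built from the vector field of De Philippis and Paolini [DP].

Besides standard facts on BV functions, subharmonic functions and Schauder theory, we use the following results.

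* **(F1)** A locally perimeter-minimizing set in $\mathbb R^d$, $d\le7$, with nonempty boundary is a half-space [G, Theorem 17.3].
* **(F2)** If $E$ is locally perimeter-minimizing in $\mathbb R^d$, $d\ge8$, and $0<r<1$, then the non-smooth points of $\partial E$ in $\overline B_1$ can be covered by $C_dr^{8-d}$ balls of radius $r$ [NV].
* **(F3)** A convex function $\Phi$ on $\mathbb R^n$ has a second-order Taylor expansion almost everywhere. For a Borel set $Z$ of such points, $|\nabla\Phi(Z)|\ge\int_Z\det D^2\Phi$ [Mc, §4].

## 2. Consequences of minimality

Put
$$U(A)=\{x:B_\varepsilon(x)\subset A\},\qquad V(A)=U(A^c),\qquad T(A)=(\partial A)^\varepsilon.$$
These sets partition $\mathbb R^d$, with $A^\varepsilon=U\cup T$ and $(A^c)^\varepsilon=V\cup T$. The sets $U,V$ are closed and at distance at least $2\varepsilon$. Recall that a positive level set of a distance function is Lebesgue null, since it has no density points.

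Minimality is preserved by multiplying both densities by a constant, and by the exchange $(A,\rho_0,\rho_1)\to(A^c,\rho_1,\rho_0)$. Also, $A/r$ is a minimizer for the budget $\varepsilon/r$ and the densities $\rho_i(r\,\cdot)$.

We have
$$J(A;D)=\mu_1(D)+\mu_1(T(A)\cap D)+\int_{A^\varepsilon\cap D}(\rho_0-\rho_1).$$
Hence, if $|\rho_1-1|\le\sigma$ and $|\rho_0-\rho_1|\le\sigma\varepsilon$ on $D$, a minimizer $A$ and a competitor $A'$ satisfy
$$(1-\sigma)|T(A)\cap D|\le(1+\sigma)|T(A')\cap D|+\sigma\varepsilon|D|.\tag{3}$$

Define
$$g(p,\nu)=\frac{f_1(p-\varepsilon\nu)-f_0(p+\varepsilon\nu)}{2\varepsilon}.$$
Then (1) reads $\varepsilon^{-1}\sum_j\operatorname{artanh}(\varepsilon\kappa_j)=g$.

**Lemma 6 (Touching).** *Let $p\in\partial A$, and let $A$ be a minimizer in $B_{2\varepsilon}(p)$ for continuous positive densities. Suppose that, near $p$, the set $A$ lies in a closed $C^2$ domain $E$ with $p\in\partial E$. Let $\nu$ and $\kappa_j$ be the outer normal and curvatures of $E$ at $p$. If $\varepsilon|\kappa_j|<1$ for all $j$ and*
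$$\overline B_\varepsilon(p+\varepsilon\nu)\cap\overline A=\{p\},\tag{4}$$
*then*
$$B_\varepsilon(p-\varepsilon\nu)\subset A\qquad\text{and}\qquad\varepsilon^{-1}\sum_j\operatorname{artanh}(\varepsilon\kappa_j)\le g(p,\nu).$$

Applied to $A^c$, the lemma gives the reverse inequality for domains touching from inside.

*Proof.* Decrease all $\kappa_j$ by a small amount, which is sent to zero at the end, and replace $E$ by the solid paraboloid with vertex $p$ and these curvatures. Then $\overline A\cap N\subset\operatorname{int}E\cup\{p\}$ for a small closed ball $N$ about $p$.

The paraboloid is the graph of a function whose Hessian has norm less than $1/\varepsilon$. It therefore has tangent balls of a fixed radius $\varepsilon'>\varepsilon$ on both sides. Its signed distance $s$, negative inside $E$, is smooth on $\{|s|<\varepsilon'\}$. The map $\Theta(y)=y+2\varepsilon\nabla s(y)$ is a diffeomorphism between neighbourhoods of $p-\varepsilon\nu$ and $p+\varepsilon\nu$, with
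$$s\circ\Theta=s+2\varepsilon,\qquad\det D\Theta(p-\varepsilon\nu)=\prod_j\frac{1+\varepsilon\kappa_j}{1-\varepsilon\kappa_j}.$$

The sets $D_t=A\cap N\cap\{s>-t\}$ shrink to $p$ as $t\downarrow0$. Put
$$A_t=A\setminus D_t,\qquad G_t=A^\varepsilon\setminus A_t^\varepsilon,\qquad W_t=U(A)\cap D_t^\varepsilon.$$
Comparison with $A_t$ gives $\mu_0(G_t)\le\mu_1(W_t)$.

By (4), $B_\varepsilon(z)\cap A\subset N$ for all $z$ in a neighbourhood $Z$ of $p+\varepsilon\nu$. Since $s$ is 1-Lipschitz,
$$z\in Z,\quad s(z)\ge\varepsilon-t\quad\Longrightarrow\quad z\notin A_t^\varepsilon.\tag{5}$$
So for small $t$ the set $G_t$ contains a neighbourhood of $p+(\varepsilon-t/2)\nu$. It follows that $|W_t|>0$.

Any limit $y$ of points of $W_t$ as $t\downarrow0$ satisfies $B_\varepsilon(y)\subset A$ and $|y-p|\le\varepsilon$. This ball is tangent to $\partial E$ at $p$, so $y=p-\varepsilon\nu$. This proves the first assertion, and shows that $W_t$ shrinks to $p-\varepsilon\nu$.

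Let $t$ be small and $y\in W_t$. Then $s(y)>-t-\varepsilon$, so $\Theta(y)\notin A_t^\varepsilon$ by (5). Also $\operatorname{dist}(\Theta(y),A)\le\varepsilon$, because $B_\varepsilon(y)\subset A$. Thus $\Theta(W_t)\subset G_t$ up to a null set, and $\mu_0(\Theta(W_t))\le\mu_1(W_t)$. Divide by $|W_t|$, let $t\downarrow0$, and take logarithms. ∎

Part (a) of the next lemma uses the competitor of [MMS]. Part (b) is a weighted variant of the density estimate of [CDNV].

**Lemma 7.** *Let $A$ be a minimizer in $B_R$ with $0\in\overline A$.*

*(a) If $0<r<R-2\varepsilon$, then $\inf_{B_r}\rho_0\le(1+2\varepsilon/r)^d\sup_{B_{r+2\varepsilon}}\rho_1$. In particular, if the $f_i$ are $L$-Lipschitz in $B_R$ and $R>4\varepsilon$, then*
$$f_0(0)-f_1(0)\le4d\varepsilon/R+2LR.\tag{6}$$

*(b) If $\varepsilon\le R=1$, and $\frac12\le\rho_0\le2$ and $\rho_1\le(1+\varepsilon/8)\rho_0$ in $B_1$, then $|A^\varepsilon\cap B_r|\ge c_dr^d$ for $0<r<1$.*

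*Proof.* Comparison with $A\setminus B_{r+\varepsilon}$ gives
$$\mu_0(A^\varepsilon\cap B_r)\le\mu_1(U\cap B_{r+2\varepsilon}).\tag{7}$$

(a) The map $x\mapsto rx/(r+2\varepsilon)$ moves points of $B_{r+2\varepsilon}$ by less than $2\varepsilon$. It therefore sends $U\cap B_{r+2\varepsilon}$ into $A^\varepsilon\cap B_r$. The latter set has positive volume, so (7) gives the first claim. Take $r=R/2$ to get (6).

(b) Put $m=|A^\varepsilon\cap B_r|$, $M=|A^\varepsilon\cap B_{r+2\varepsilon}|$ and $\omega=|B_1|^{1/d}$. Then $\omega\varepsilon\le M^{1/d}\le\omega$. Subtracting $\mu_0(U\cap B_r)$ from (7) gives
$$|T\cap B_r|\le\tfrac\varepsilon2M+8(M-m).$$
Since $(U\cap B_r)+B_\varepsilon\subset A^\varepsilon\cap B_{r+2\varepsilon}$, the Brunn–Minkowski inequality gives
$$|U\cap B_r|\le(M^{1/d}-\omega\varepsilon)^d\le M-\omega\varepsilon M^{1-1/d}.$$
The two left sides add up to $m$. Hence
$$\tfrac12\omega\varepsilon M^{1-1/d}\le9(M-m)\le9dM^{1-1/d}(M^{1/d}-m^{1/d}).$$
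So $|A^\varepsilon\cap B_r|^{1/d}$ grows by at least $c\varepsilon$ when $r$ grows by $2\varepsilon$. Since $B_\varepsilon\subset A^\varepsilon$, the claim follows. ∎

Write $A\in\mathcal M(\varepsilon,\ell)$ if $0\in\partial A$ and $A$ is a minimizer in $B_\ell$ for the budget $\varepsilon$ and some $f_0,f_1$ that are $\varepsilon/\ell^2$-Lipschitz there. The set in Theorem 1 belongs to this class. If $A\in\mathcal M(\varepsilon,\ell)$, then $A/r\in\mathcal M(\varepsilon/r,\ell/r)$. If also $\ell>4\varepsilon$, then (6), applied to $A$ and $A^c$, gives
$$|f_0-f_1|\le C\varepsilon/\ell\quad\text{in }B_\ell.\tag{8}$$

## 3. Flatness implies regularity

Let $n=d-1$, write $x=(x',x_d)$, and let $B'_r$ denote balls in $\mathbb R^n$. Say that $A$ is *$\sigma$-flat in $B_r$* if, after a rotation,
$$B_r\cap\{x_d<-\sigma r\}\subset A\cap B_r\subset\{x_d\le\sigma r\}.$$

**Proposition 8.** *There is $\delta_0=\delta_0(d)>0$ with the following property. Let $A\in\mathcal M(\varepsilon,\ell)$ be $\delta_0$-flat in $B_4$, with $\varepsilon\le\delta_0$ and $\ell\ge1/\delta_0$. Then $\partial A\cap(B_1'\times(-1,1))$ is the graph of a function $u$ with $\|u\|_{C^{2,1/2}}\le1$, and all its points are regular.*

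### Setup

Let $\mathcal C=\overline{B'_1}\times[-1,1]$. For small $\delta>0$ consider the following hypothesis.

**(H$_\delta$)** $A$ is a minimizer in $B_2$ and $\varepsilon\le\delta$. In $B_2$, the $f_i$ are $\delta^2\varepsilon$-Lipschitz and $|f_0-f_1|\le\delta^2\varepsilon$. Moreover $\mathcal C\cap\{x_d<-\delta^2\}\subset\operatorname{int}A$ and $\mathcal C\cap\overline A\subset\{x_d\le\delta^2\}$.

Under (H$_\delta$), $|g|\le\delta^2$, and $g$ is $\delta^2$-Lipschitz in each variable. The compact set $\Gamma=\partial A\cap\mathcal C$ meets every vertical segment of $\mathcal C$. On each segment, the points above the highest point of $\Gamma$ lie outside $\overline A$, and those below the lowest lie in $\operatorname{int}A$.

The subgraph of a function $\psi$ has outer normal $\nu(D\psi)$, and its curvatures are the eigenvalues of $-\alpha(D\psi)D^2\psi\,\alpha(D\psi)$, where
$$\nu(\xi)=\frac{(-\xi,1)}{\sqrt{1+|\xi|^2}},\qquad\alpha(\xi)=(1+|\xi|^2)^{-1/4}(I+\xi\otimes\xi)^{-1/2}.$$
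So (1) becomes $\mathcal F[\psi]=0$, where
$$\mathcal F[\psi]=F(D^2\psi,D\psi)+g\big((x',\psi),\nu(D\psi)\big),\qquad F(M,\xi)=\varepsilon^{-1}\operatorname{tr}\operatorname{artanh}\big(\varepsilon\alpha(\xi)M\alpha(\xi)\big).$$
The derivative $D_MF$ is positive definite when $\varepsilon|\kappa_j|<1$. Near $(0,0)$ the function $F$ is smooth uniformly in $\varepsilon\le1$, with $F(0,\xi)=0$ and $D_MF(0,0)=I$.

For a polynomial of degree at most two (a *quadratic*), let $\|\cdot\|$ be the largest absolute value of its coefficients. Let $P,\phi$ be quadratics with $\|P\|\le\delta^{2/3}$, $\mathcal F[P](0)=0$ and $\|\phi\|\le K$. Let $0<r\le1$ and put
$$P_\phi=P+\delta r^{5/2}\phi(\cdot/r).$$
Then, as $\delta\to0$,
$$\mathcal F[P_\phi](x')=\delta r^{1/2}\big(\Delta\phi+O_K(\delta^{1/3})\big)\qquad\text{for }|x'|\le r.\tag{9}$$
To see this, compare with $\mathcal F[P](0)$. The change of Hessian contributes $\delta r^{1/2}(\Delta\phi+O_K(\delta^{2/3}))$. The gradient changes by $O_K(\delta^{2/3}r)$, which contributes $O_K(\delta^{4/3}r)$ because $|D_\xi F|\le C|M|$. Finally, $g$ changes by $O_K(\delta^2r)$.

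### The improvement step

Fix $\theta\in(0,\frac12)$ and $C_1$, depending only on $d$, such that the second-order Taylor polynomial $Q_0$ at $0$ of any harmonic function $u:B_1'\to[-1,1]$ satisfies
$$\|Q_0\|\le C_1-1,\qquad|u-Q_0|\le\tfrac12\theta^{5/2}\ \text{ on }\overline{B'_\theta}.\tag{10}$$

**Lemma 9.** *There is $\delta_1(d)>0$ such that the following holds. Assume (H$_\delta$) with $\delta\le\delta_1$. Let $0<r\le1$, and let $P$ be a quadratic with $\|P\|\le\delta^{2/3}$ and $\mathcal F[P](0)=0$. Suppose that for $x\in\Gamma$,*
$$|x_d-P(x')|\le\begin{cases}\delta r^{5/2}&\text{if }|x'|\le r,\\ \delta^{2/3}|x'|^2&\text{if }|x'|>r.\end{cases}\tag{11}$$
*Then there is a quadratic $Q$ with $\|Q\|\le C_1$ and $\mathcal F[P_Q](0)=0$, such that $|x_d-P_Q(x')|\le\delta(\theta r)^{5/2}$ on $\Gamma\cap\{|x'|\le\theta r\}$.*

*Proof.* Suppose there is a sequence of counterexamples with $\delta=\delta_k\to0$. We omit the index $k$ from $A,\Gamma,P,r,\varepsilon,\delta$. Define the compact sets
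$$\Gamma_k=\big\{(y,t)\in\overline{B_1'}\times[-1,1]:\ (ry,P(ry)+\delta r^{5/2}t)\in\Gamma\big\}.$$
Along a subsequence they converge in Hausdorff distance to a set $\Gamma_\infty$. Let $u_k^+(y)$ and $u_k^-(y)$ be the largest and smallest $t$ in the fibre of $\Gamma_k$ over $y$. Define $u^\pm$ from $\Gamma_\infty$ in the same way. The upper functions are upper semicontinuous and the lower ones are lower semicontinuous. We will show that $u^+=u^-$ is harmonic in $B_1'$.

*Step 1: contact points.* Call $y$ a *$K$-contact point* if $|y|\le1-1/K$ and some quadratic $\phi_0$ with $\|\phi_0\|\le K$ satisfies $\phi_0\ge u_k^+$ on $B'_{1/K}(y)$, with equality at $y$. We claim that for fixed $K$ and large $k$, at every such point:

* **(a)** If a quadratic $\phi$ with $\|\phi\|\le K$ and $D\phi(y)=D\phi_0(y)$ touches $u_k^+$ from above at $y$, in however small a neighbourhood, then $\Delta\phi\ge-C_K\delta^{1/3}$.
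* **(b)** Either $u_k^+(y)=u_k^-(y)$, or $y$ belongs to $Y_k=\{\delta r^{5/2}(u_k^+-u_k^-)\ge\varepsilon\}$.

Let $\psi=P_{\phi_0}$, $p=(ry,\psi(ry))\in\Gamma$ and $\nu=\nu(D\psi(p'))$. We verify (4). Let $x\in\overline A\cap\mathcal C$. If $|x'-p'|<r/K$, then $x_d\le\psi(x')$. Otherwise $\max(r,|x'|)\le(K+1)|x'-p'|$, and (11) gives $x_d\le\psi(x')+C_K\delta^{2/3}|x'-p'|^2$. In both cases
$$(x-p)\cdot\nu\le C_K\delta^{2/3}|x-p|^2.$$
For large $k$ the ball $\overline B_\varepsilon(p+\varepsilon\nu)$ lies in $\mathcal C$, and its points satisfy $(x-p)\cdot\nu\ge|x-p|^2/(2\varepsilon)$. Thus (4) holds.

Lemma 6, applied to the subgraph of $P_\phi$, gives $\mathcal F[P_\phi](p')\ge0$. By (9) this proves (a). Taking $\phi=\phi_0$, the lemma also gives $B_\varepsilon(p-\varepsilon\nu)\subset A$. Since $\nu_d\ge\frac12$, this ball contains $p-te_d$ for $0<t<\varepsilon$. This proves (b).

Symmetric statements hold for $u_k^-$.

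*Step 2: $u^+$ is subharmonic and $u^-$ is superharmonic.* Let $\phi$ be a quadratic such that $u^+-\phi$ has a strict local maximum at $y\in B_1'$. By Hausdorff convergence, $u_k^+-\phi$ attains its maximum over a fixed small closed ball about $y$ at points $y_k\to y$. These are $K$-contact points for a fixed $K$, so (a) gives $\Delta\phi\ge0$. Thus $u^+$ is subharmonic in the viscosity sense, and hence in the usual sense. The argument for $u^-$ is the same.

*Step 3: contact points fill most of the ball.* Fix $a>9$ and define
$$v(z)=\max_{|y|\le1}\Big(u_k^+(y)-\frac a2|y-z|^2\Big),\qquad\Phi(z)=\frac{v(z)}a+\frac{|z|^2}2.$$
The function $\Phi$ is convex, and every maximizer $y$ belongs to $\partial\Phi(z)$. Let $X_k^+$ be the compact set of maximizers corresponding to $|z|\le1-3/\sqrt a$. They satisfy $|y-z|\le2/\sqrt a$. They are therefore $K$-contact points for all sufficiently large $K=K(a)$, with $\phi_0=v(z)+\frac a2|\cdot-z|^2$.

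Let $z_0$ be such a point $z$ at which $\Phi$ has a second-order expansion. Put $y_0=\nabla\Phi(z_0)$ and $N=D^2\Phi(z_0)\ge0$. Let $B$ be the symmetric matrix obtained from $N$ by replacing each eigenvalue $\lambda$ by $\min(1/\lambda,2n)$. Then $BNB\le B$. For small $e\in\mathbb R^n$,
$$\begin{aligned}u_k^+(y_0+e)&\le v(z_0+Be)+\tfrac a2|y_0-z_0+(I-B)e|^2\\&=u_k^+(y_0)+a(y_0-z_0)\cdot e+\tfrac a2\,e\cdot(I-2B+BNB)e+o(|e|^2)\\&\le u_k^+(y_0)+a(y_0-z_0)\cdot e+\tfrac a2\,e\cdot(I-B)e+o(|e|^2).\end{aligned}$$
Apply (a) to this last quadratic plus $\sigma|e|^2$, and let $\sigma\downarrow0$. We get $\operatorname{tr}B\le n+o(1)$ as $k\to\infty$, uniformly in $z_0$. So no eigenvalue of $B$ equals $2n$, and $B=N^{-1}$. The arithmetic–geometric mean inequality gives $\det N\ge1-o(1)$. By (F3),
$$|B_1'\setminus X_k^+|\le C/\sqrt a+o(1).\tag{12}$$
The same bound holds for the set $X_k^-$ obtained by touching $u_k^-$ from below.

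*Step 4: $|Y_k|\to0$.* If $Y_k\ne\emptyset$, then $\varepsilon\le2\delta r$. By (11), the set $\Gamma\cap\{|x'|\le r\}$ lies in $\{|x_d-P(0)|<b\}$, where $b=C\delta^{2/3}r$. Put
$$A'=A\setminus\{|x'|<r-\varepsilon,\ |x_d-P(0)|<b\},\qquad D=\{|x'|<r,\ |x_d-P(0)|<b+\varepsilon\}.$$
In $\mathcal C\cap\{|x'|<r-\varepsilon\}$, the set $A'$ coincides with a horizontal half-space. Therefore
$$|T(A')\cap D|\le2\varepsilon|B_r'|+C\varepsilon r^{n-1}(b+\varepsilon)=2\varepsilon|B_r'|+o(\varepsilon r^n).$$
On the other hand, for $|y|<1$ the vertical line over $ry$ meets $T(A)\cap D$ in length at least $2\varepsilon$. If $y\in Y_k$, the length is at least $3\varepsilon$. So
$$|T(A)\cap D|\ge2\varepsilon|B_r'|+\varepsilon r^n|Y_k|.$$
After normalizing $\rho_1(0)=1$, inequality (3) holds with $\sigma\to0$. It gives $|Y_k|\to0$.

*Step 5: $u^+=u^-$.* Let $y\in(X_k^+\cap X_k^-)\setminus Y_k$. By (b), $u_k^+(y)=u_k^-(y)$. The two touching paraboloids then give
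$$|t-u_k^+(y)|\le2a|\tilde y-y|\qquad\text{for all }(\tilde y,t)\in\Gamma_k.$$
If this holds for infinitely many $k$, then $u^+(y)=u^-(y)$. By (12), Step 4 and Fatou's lemma, $|\{u^+\ne u^-\}|\le C/\sqrt a$.

Since $a$ is arbitrary, the nonnegative subharmonic function $u^+-u^-$ vanishes almost everywhere. By the sub-mean value inequality it vanishes everywhere in $B_1'$. Thus, over $B'_1$, the set $\Gamma_\infty$ is the graph of a harmonic function $u$ with $|u|\le1$.

*Step 6: conclusion.* Let $Q_0$ be as in (10), so that $\Delta Q_0=0$. By (9) and the intermediate value theorem, there are $b_k\to0$ such that $Q=Q_0+b_k|y|^2$ satisfies $\mathcal F[P_Q](0)=0$. By (10) and Hausdorff convergence, $|t-Q(y)|\le\theta^{5/2}$ on $\Gamma_k\cap\{|y|\le\theta\}$ for large $k$. This contradicts the choice of the sequence. ∎

### Proof of Proposition 8

Fix a small $\delta\le\delta_1$. If $\delta_0$ is small enough, (8) shows that (H$_\delta$) holds for every translate $A-(x_0',0)$ with $|x_0'|\le2$. Consider one such translate.

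Since $|g|\le\delta^2$, there is $P_0=b|x'|^2$ with $|b|\le\delta^2$ and $\mathcal F[P_0](0)=0$. It satisfies (11) with $r=1$. We apply Lemma 9 repeatedly with $r_k=\theta^k$. This produces quadratics $P_{k+1}=P_k+\delta r_k^{5/2}Q_k(\cdot/r_k)$ with
$$|x_d-P_k(x')|\le\delta r_k^{5/2}\quad\text{on }\Gamma\cap\{|x'|\le r_k\}.$$

To check that the iteration can continue, sum the increments. This gives $\|P_k\|\le C\delta$, and $|P_k-P_j|\le C\delta r_j^{5/2}$ on $\overline{B'_{r_j}}$ for $j\le k$, with $C=C(d)$. Consequently
$$|x_d-P_k(x')|\le C\delta|x'|^{5/2}\quad\text{on }\Gamma\cap\{|x'|>r_k\}.$$
So the hypotheses of Lemma 9 persist, provided $C\delta\le\delta^{2/3}$.

The limit $P_\infty$ satisfies $\|P_\infty\|\le C\delta$ and $|x_d-P_\infty(x')|\le C\delta|x'|^{5/2}$ on all of $\Gamma$. In particular, the fibre of $\Gamma$ over $0$ is a single point. This holds for every translate. Hence $\partial A\cap(B_2'\times(-1,1))$ is the graph of a function $u$ that has such a quadratic approximation at every point. By the standard characterization of Hölder spaces, $\|u\|_{C^{2,1/2}(B'_{3/2})}\le C\delta$.

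At points over $B_1'$, the graph itself is now an admissible test surface in Lemma 6, from both sides. This gives (1). ∎

## 4. Proof of Theorem 1 and its corollaries

We normalize sets $E$ of locally finite perimeter so that $\partial E$ is the support of the perimeter measure.

**Proposition 10.** *Let $A_k\in\mathcal M(\varepsilon_k,\ell_k)$ with $\varepsilon_k\to0$ and $\ell_k\to\infty$. A subsequence converges in $L^1_{\rm loc}$ to a locally perimeter-minimizing set $E\subset\mathbb R^d$ with $0\in\partial E$. Each compact subset of $\operatorname{int}E$ eventually lies in $A_k$, and each compact subset of $\mathbb R^d\setminus\overline E$ eventually lies in $A_k^c$.*

*Proof.* Write $\varepsilon=\varepsilon_k$ and $T_k=T(A_k)$, and normalize $\rho_1(0)=1$. By (8), inequality (3) holds on each fixed ball with $\sigma\to0$. Comparison with $A_k\setminus B_t$ gives $|T_k\cap B_t|\le C_t\varepsilon$.

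*Compactness.* Let $s_k=\operatorname{dist}(\cdot,A_k)-\operatorname{dist}(\cdot,A_k^c)$. Let $\varphi_k$ be the truncation of $\frac12-\frac{s_k}{2\varepsilon}$ to $[0,1]$. Then $\varphi_k=1_{A_k}$ outside $T_k$, and $|\nabla\varphi_k|\le1_{T_k}/(2\varepsilon)$ almost everywhere. By BV compactness, along a subsequence, $A_k$ and $A_k^\varepsilon$ converge in $L^1_{\rm loc}$ to a set $E$, and
$$\operatorname{Per}(E;B_t)\le\liminf_k\frac{|T_k\cap B_t|}{2\varepsilon}.$$

*Minimality.* Let $F$ be a bounded smooth set. Put $A'=(F\cap B_t)\cup(A_k\setminus B_t)$ and $N_t=B_{t+\varepsilon}\setminus B_{t-\varepsilon}$. If $x\notin T(F)\cup T_k\cup(A_k\triangle F)$, then $B_\varepsilon(x)$ lies in both $A_k$ and $F$, or is disjoint from both. Hence
$$|T(A')\cap B_{t+\varepsilon}|\le|T(F)\cap B_{t+\varepsilon}|+|N_t\cap T_k|+|N_t\cap(A_k\triangle F)|.$$
Insert this in (3), divide by $2\varepsilon$, integrate over $t\in(R,R+1)$, and let $k\to\infty$. Each point belongs to $N_t$ for a set of $t$ of length at most $2\varepsilon$. We obtain
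$$\int_R^{R+1}\operatorname{Per}(E;B_t)\,dt\le\int_R^{R+1}\operatorname{Per}(F;B_t)\,dt+|(E\triangle F)\cap(B_{R+2}\setminus B_R)|.$$
By smooth approximation, this holds for every $F$ of locally finite perimeter. If $E\triangle F\Subset B_R$, it says that $\operatorname{Per}(E;B_R)\le\operatorname{Per}(F;B_R)$.

*Uniform convergence.* Suppose $x_k\in\overline{A_k}$ and $x_k\to x$ along a subsequence. Lemma 7(b), centred at $x_k$, gives $|E\cap B_r(x)|\ge cr^d$ for $r<1$. So $x\in\overline E$. The same argument applies to the complements, and the remaining assertions follow. ∎

**Proof of Theorem 1(i).** There is $K\ge1/\delta_0$ such that every set in $\mathcal M(\varepsilon',\ell')$ with $\varepsilon'\le1/K$ and $\ell'\ge K$ is $\delta_0$-flat in $B_4$. Otherwise, by Proposition 10 and (F1), a sequence of counterexamples would converge locally uniformly to a half-space, which is absurd.

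If $\varepsilon\le\ell/K^2$, this applies to $A/r$ with $r=\ell/K$. Proposition 8 gives the result. ∎

**Proof of Theorem 1(ii).** By (F2), we can fix $\vartheta=\vartheta(d,\eta)\in(0,\frac12)$ such that the non-smooth points in $\overline B_1$ of any entire perimeter minimizer are covered by at most $\vartheta^{-(d-8+\eta)}$ open balls of radius $\vartheta/2$.

We claim that there is $K\ge1$ with the following property. If $A'\in\mathcal M(\varepsilon',\ell')$ with $\varepsilon'\le1/K$ and $\ell'\ge K$, then $\operatorname{Sing}A'\cap\overline B_1$ is covered by at most $\vartheta^{-(d-8+\eta)}$ balls of radius $\vartheta$ centred on that set.

Suppose not, and let counterexamples $A_k$ converge to $E$ as in Proposition 10. Let $x_k\in\operatorname{Sing}A_k$ converge to $x$. Then $x\in\partial E$. If $\partial E$ were smooth near $x$, then for a small fixed $r$ and large $k$ the set $A_k$ would be $\delta_0$-flat in $B_{4r}(x_k)$. Proposition 8 would then make $x_k$ regular. So $x$ is a non-smooth point of $\partial E$. The balls chosen for $E$ therefore cover $\operatorname{Sing}A_k\cap\overline B_1$ for large $k$. Recentring them and doubling their radii gives a contradiction.

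Now apply the claim successively to the sets $(A-x)/r_j$, where $r_j=\vartheta^j\ell/(4K)$, starting from $x=0$ and continuing while $r_j\ge K\varepsilon$. All centres $x$ stay in $B_{\ell/2}$, so $A-x\in\mathcal M(\varepsilon,\ell/2)$. We end with at most $C(\ell/\varepsilon)^{d-8+\eta}$ balls of radius less than $K\varepsilon$. Each is covered by a bounded number of balls of radius $\varepsilon$. ∎

**Proof of Corollary 2.** Let $x\in\partial A\cap K$. Lemma 7(a) with $r=\varepsilon$ gives $\rho_0(x)\le3^d\rho_1(x)+C\varepsilon$, and likewise with the indices exchanged. For small $\varepsilon$, both densities are therefore uniformly bounded below on a ball of fixed radius about $x$. Theorem 1(i) applies with $\ell\ge c\sqrt\varepsilon$. ∎

**Proof of Corollary 4.** In [CDNV], sets are identified with their points of density one. Passing to that representative can only shrink $T$. So a Class A minimizer is a minimizer in $\mathbb R^d$ in our sense, with $\rho_0=\rho_1=1$.

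Let $d\le7$ and $\partial A\ne\emptyset$. Apply Theorem 1(i) with $L=0$ and let $R\to\infty$. All curvatures vanish, and in arbitrarily large balls $\partial A$ is a single graph with $A$ on one side. Hence $A$ is a half-space. The case $d\ge8$ is Theorem 3(i), which we prove next. ∎

## 5. The Simons cone: proof of Theorem 3

All maps below fix the variable $z$, so we omit it. Let $s=|x|$ and $t=|y|$. Then
$$U_0:=U(\mathsf S)=\{s-t\ge\sqrt2\varepsilon\},\qquad V_0:=V(\mathsf S)=\{t-s\ge\sqrt2\varepsilon\}.$$
For both choices of densities we will construct a diffeomorphism $\Theta$, from a full-measure open subset of $V_0^c$ onto a subset of $U_0$, such that
$$|\Theta(p)-p|=2\varepsilon,\qquad\rho_1(\Theta(p))\,|\det D\Theta(p)|>\rho_0(p).\tag{13}$$

**Why (13) suffices.** Let $A$ be a competitor, with associated sets $U,V$. If $p\in V$ and $\Theta(p)\in U$, then $\Theta(p)$ lies in the null set $\{\operatorname{dist}(\cdot,V)=2\varepsilon\}$. So $\Theta$ maps almost all of $V\setminus V_0$ into $U_0\setminus U$. Using also the symmetry $x\leftrightarrow y$, we get
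$$\mu_0(V\setminus V_0)\le\mu_1(U_0\setminus U),\qquad\mu_1(U\setminus U_0)\le\mu_0(V_0\setminus V).$$
The energy of $A$ minus that of $\mathsf S$ is the sum of the right sides minus the sum of the left sides. Thus $\mathsf S$ is a minimizer.

Each inequality is strict unless its left side vanishes. So if $A$ minimizes $J$ in case (ii), all four sets are null. Since $U,V$ are closed, it follows that $U_0\subset U$ and $V_0\subset V$. Hence $U_0^\varepsilon\subset A$ and $V_0^\varepsilon\subset A^c$. In the region $\{s+t>\sqrt2\varepsilon\}$, the sets $U_0^\varepsilon$ and $V_0^\varepsilon$ are $\{s>t\}$ and $\{s<t\}$. Finally, the nonzero curvatures of $\partial\mathsf S$ are $\pm1/(\sqrt2s)$. This gives the remaining assertions of (ii).

**The map.** Let $X=(s^2x,-t^2y)/\sqrt{s^6+t^6}$ be the unit vector field of [DP]. Put
$$\tau=t/s,\qquad q=\tau^2,\qquad c(\tau)=(1+\tau^6)^{-1/2},\qquad\lambda=\varepsilon c(\tau)/s.$$
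On $O=\{0<t<s,\ \lambda<1\}$ define
$$\Psi_\pm(x,y)=(x,y)\pm\varepsilon X=\big((1\pm\lambda)x,\ (1\mp q\lambda)y\big).$$
These maps preserve the directions of $x$ and $y$. The radii of the image point are
$$\hat s=s\pm\varepsilon c(\tau),\qquad\hat t=\tau\hat s\mp\varepsilon(\tau+\tau^3)c(\tau).$$
Differentiating at fixed $\hat s$ gives
$$\partial_\tau\hat t=s(1\mp\beta\lambda),\qquad\beta=\frac{3q(1-q^2)}{1+q^3}=\frac{3q(1-q)}{1-q+q^2}.$$
Since $1-q+q^2\ge\max(q,\frac34)$, we have
$$0\le\beta\le3(1-q),\qquad\beta\le4q(1-q)\le1.\tag{14}$$
In particular, $\partial_\tau\hat t>0$ on $O$.

For $\Psi_-$, the set $O$ corresponds to $\hat s>0$ and $0<\tau<1$. At fixed $\hat s$, the radius $\hat t$ increases from $0$ to $\hat s+\sqrt2\varepsilon$. So $\Psi_-$ is a diffeomorphism onto a full-measure subset of $V_0^c$.

For $\Psi_+$, the set $O$ corresponds to $\hat s>2\varepsilon c(\tau)$ and $0<\tau<1$. At fixed $\hat s$, this is empty or an interval $(\tau_0,1)$, on which $\hat t$ increases to $\hat s-\sqrt2\varepsilon$. So $\Psi_+$ is a diffeomorphism onto a subset of $U_0$.

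Set $\Theta=\Psi_+\circ\Psi_-^{-1}$. It moves every point by exactly $2\varepsilon$.

**The Jacobian.** The Jacobians of $\Psi_\pm$ are $j_\pm=(1\pm\lambda)^3(1\mp q\lambda)^3(1\mp\beta\lambda)$. Therefore
$$\log\frac{j_+}{j_-}=2\sum_{m\text{ odd}}\frac{\lambda^m}m\,(3-3q^m-\beta^m).$$
By (14), each bracket is at least $3(1-q)-\beta\ge0$. The bracket for $m=3$ is at least $(1-q)(3-q+3q^2)\ge2(1-q)$. Hence
$$\log(j_+/j_-)\ge\tfrac43\lambda^3(1-q)>0.\tag{15}$$
This proves (13) for constant densities.

**The Gaussian weights.** A direct computation gives
$$f_1\circ\Psi_+-f_0\circ\Psi_-=s^2\big[(1-q)-6\lambda(1-q^2)+\lambda^2(1-q^3)\big]\ge s^2(1-q)(1-12\lambda).$$
If $\lambda\le1/12$, this is nonnegative. If $\lambda>1/12$, it is at least $-12\varepsilon^2(1-q)/\lambda$, because $s\le\varepsilon/\lambda$. In that case $\varepsilon\le1/432$ gives $12\varepsilon^2<\frac43\lambda^4$. In both cases, adding (15) proves (13). ∎

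## 6. Nondegenerate data: proof of Theorem 5

The hypersurface $\Sigma$ is compact. For a small function $w$ on $\Sigma$, let $E_w$ be the closed domain obtained from $\{h\ge0\}$ by moving each boundary point $x$ to $p=x+w(x)\nu_0(x)$. With $\nu,\kappa_j$ the normal and curvatures of $E_w$ at $p$, define
$$\mathcal G(w,\varepsilon)(x)=f_1(p-\varepsilon\nu)-f_0(p+\varepsilon\nu)-2\sum_j\operatorname{artanh}(\varepsilon\kappa_j).$$
Equation (1) is $\mathcal G=0$. We can write
$$\mathcal G(w,\varepsilon)=h(x+w\nu_0)+\varepsilon\,\mathcal K(x,w,\nabla w,\nabla^2w,\varepsilon),$$
where $\mathcal K$ is smooth up to $\varepsilon=0$.

Fix $\tau,c_0>0$ so that the following hold for $\|w\|_{C^2}\le4\tau$ and all small $\varepsilon$:

* $\mathcal K$ is uniformly elliptic;
* $\partial E_w$ has tangent balls of a fixed radius on both sides;
* $\frac d{dt}\mathcal G(w+t,\varepsilon)|_{t=0}\le-c_0$.

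Let $A$ be any minimizer. One exists by [BGM].

*Step 1: comparison.* The growth assumption implies that $\log(1+|h|)$ is Lipschitz. So the $f_i$ are $C(1+|h(x)|)$-Lipschitz in $B_1(x)$. For $x\in\overline A$, estimate (6) with $R=\sqrt\varepsilon$ gives $-h(x)\le C\sqrt\varepsilon(1+|h(x)|)$. Thus $h\ge-C\sqrt\varepsilon$ on $\overline A$, and likewise $h\le C\sqrt\varepsilon$ on $\overline{A^c}$. For small $\varepsilon$ this yields $E_{-\tau}\subset A\subset E_\tau$.

We claim that whenever $\|w\|_{C^2}\le\tau$ and $e:=\|\mathcal G(w,\varepsilon)\|_\infty/c_0\le\tau$,
$$\operatorname{int}E_{w-e}\subset A\subset E_{w+e}.\tag{16}$$
Let $t\in[0,2\tau]$ be least with $\overline A\subset E_{w+t}$. If $t>0$, then $\partial E_{w+t}$ touches $\overline A$. At a touching point, Lemma 6 gives $0\le\mathcal G(w+t,\varepsilon)\le c_0e-c_0t$. So $t\le e$. The other inclusion is symmetric.

*Step 2: approximate solutions.* We have $\mathcal G(0,0)=0$, and $D_w\mathcal G(0,0)$ is multiplication by $-|\nabla h|\ne0$. Solving order by order in $\varepsilon$ gives functions $w_j\in C^\infty(\Sigma)$ such that
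$$w^N=\sum_{j=1}^N\varepsilon^jw_j\quad\text{satisfies}\quad\mathcal G(w^N,\varepsilon)=O(\varepsilon^{N+1})$$
for every $N$. The first equation is
$$|\nabla h|\,w_1=-2H-\nabla(f_0+f_1)\cdot\nu_0.$$
Since $\rho_0=\rho_1$ on $\Sigma$, the function $w_1$ equals the right side of (2). By (16), $\partial A$ lies between the graphs of $w^N\pm C_N\varepsilon^{N+1}$.

*Step 3: regularity and uniqueness.* Let $p\in\partial A$. Then $A-p\in\mathcal M(\varepsilon,c\sqrt\varepsilon)$. Put $r=\delta_0c\sqrt\varepsilon$. By Step 2, $\partial A$ lies within $C\varepsilon$ of $\Sigma$. So $A$ is $O(\sqrt\varepsilon)$-flat in $B_{4r}(p)$, in the direction of the normal to $\Sigma$ through $p$.

Proposition 8 applies to $(A-p)/r$. It shows that $\partial A$ meets each short normal segment of $\Sigma$ exactly once, and transversally. Hence $\partial A=\partial E_{w_A}$ for a smooth function $w_A$ with $\mathcal G(w_A,\varepsilon)=0$.

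Since $r^2\le C\varepsilon$, the rescaled function $g$ is bounded in every $C^k$, uniformly in $\varepsilon$. Schauder estimates at scale $r$ therefore give $\|w_A\|_{C^k}\le C_k\varepsilon^{-k}$. Apply the interpolation inequality $\|v\|_{C^k}\le C\|v\|_{C^0}^{1/2}\|v\|_{C^{2k}}^{1/2}$ to $v=w_A-w^N$, with $N=2k+1$. This gives
$$\|w_A\|_{C^k}\le C_k\varepsilon.$$
For small $\varepsilon$ we may thus use $w=w_A$ and $e=0$ in (16). It follows that every minimizer lies between $\operatorname{int}E_{w_A}$ and $E_{w_A}$. This proves uniqueness. Set $w(\cdot,\varepsilon)=w_A$.

*Step 4: dependence on the budget.* The linearization of $\mathcal G$ at $w(\cdot,\varepsilon)$ has the form
$$\varepsilon(a^{ij}\nabla_{ij}+b^i\nabla_i)-m,\qquad m\ge c_0.$$
The matrix $a^{ij}$ is uniformly elliptic, and the coefficients are bounded in every $C^k$. By the maximum principle and Schauder theory, this operator is invertible from $C^{k+2,1/2}(\Sigma)$ to $C^{k,1/2}(\Sigma)$. The norm of its inverse is bounded by a power of $1/\varepsilon$.

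The implicit function theorem gives a smooth local branch of solutions through each $w(\cdot,\varepsilon)$. By (16), this branch coincides with $w$. So $w$ is smooth for $\varepsilon>0$. Differentiating $\mathcal G=0$ repeatedly shows that each derivative of $w$ in $(x,\varepsilon)$ is bounded by a power of $1/\varepsilon$.

Finally, interpolate on $\Sigma\times[\varepsilon/2,\varepsilon]$ between these bounds and $|w-w^N|\le C_N\varepsilon^{N+1}$. This gives
$$\|w-w^N\|_{C^k(\Sigma\times[\varepsilon/2,\varepsilon])}\le C_{N,k}\,\varepsilon^{(N+1)/2-m_k},$$
with $m_k$ independent of $N$. Taking $N$ large shows that all derivatives of $w$ extend continuously to $\varepsilon=0$, with $w(\cdot,0)=0$ and $\partial_\varepsilon w(\cdot,0)=w_1$. ∎

## References

[BCM] A. N. Bhagoji, D. Cullina, P. Mittal, *Lower bounds on adversarial robustness from optimal transport*, NeurIPS 2019.

[BGM] L. Bungert, N. García Trillos, R. Murray, *The geometry of adversarial training in binary classification*, Inf. Inference 12 (2023); arXiv:2111.13613.

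[BS] L. Bungert, L. Schmitt, *Duality for the adversarial total variation*, arXiv:2604.18540.

[BSt] L. Bungert, K. Stinson, *Gamma-convergence of a nonlocal perimeter arising in adversarial machine learning*, Calc. Var. PDE 63 (2024).

[CDNV] A. Cesaroni, S. Dipierro, M. Novaga, E. Valdinoci, *Minimizers for nonlocal perimeters of Minkowski type*, Calc. Var. PDE 57 (2018); arXiv:1704.03195.

[CLL] A. Chambolle, S. Lisini, L. Lussardi, *A remark on the anisotropic outer Minkowski content*, Adv. Calc. Var. 7 (2014).

[DP] G. De Philippis, E. Paolini, *A short proof of the minimality of Simons cone*, Rend. Semin. Mat. Univ. Padova 121 (2009).

[G] E. Giusti, *Minimal Surfaces and Functions of Bounded Variation*, Birkhäuser, 1984.

[GM] N. García Trillos, R. Murray, *Adversarial classification: necessary conditions and geometric flows*, J. Mach. Learn. Res. 23 (2022); arXiv:2011.10797.

[Mc] R. J. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).

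[MM] R. Morris, R. Murray, *Uniform convergence of adversarially robust classifiers*, arXiv:2406.14682.

[MMS] R. Morris, R. Murray, K. Stinson, *On the tradeoff between robustness and geometric accuracy in adversarial training*, arXiv:2610.22955.

[NV] A. Naber, D. Valtorta, *The singular structure and regularity of stationary varifolds*, J. Eur. Math. Soc. 22 (2020); arXiv:1505.03428.

[PJ] M. S. Pydi, V. Jog, *Adversarial risk via optimal transport and optimal couplings*, arXiv:1912.02794.

[S1] O. Savin, *Small perturbation solutions for elliptic equations*, Comm. PDE 32 (2007).

[S2] O. Savin, *Regularity of flat level sets in phase transitions*, Ann. of Math. 169 (2009).
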